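\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\nc}{\newcommand}
\nc{\RR}{\mathbb{R}} \nc{\CC}{\mathbb{C}} \nc{\ZZ}{\mathbb{Z}} \nc{\TT}{\mathbb{T}}
\nc{\sca}{\mathcal{S}} \nc{\lca}{\mathcal{L}} \nc{\dca}{\mathcal{D}} \nc{\nca}{\mathcal{N}}
\nc{\pca}{\mathcal{P}} \nc{\vca}{\mathcal{V}} \nc{\oca}{\mathcal{O}} \nc{\cca}{\mathcal{C}}
\nc{\la}{\langle} \nc{\ra}{\rangle} \nc{\unm}{\tfrac{1}{2}} \nc{\ep}{\varepsilon}
\nc{\ol}{\overline} \nc{\Ro}{\mathring{R}}
\nc{\ricci}{\operatorname{Rc}} \nc{\Ricci}{\operatorname{Ric}} \nc{\Riem}{\operatorname{Rm}}
\nc{\Hess}{\operatorname{Hess}} \nc{\Pol}{\operatorname{Pol}} \nc{\tr}{\operatorname{tr}}
\nc{\dv}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

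\title{On finite time singularities of the symplectic curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
J. Streets and G. Tian conjectured that the symplectic curvature flow on a compact manifold exists until its cohomology class reaches the boundary of the symplectic cone. We prove that this fails on every compact symplectic manifold of dimension at least six, including tori, solvmanifolds and Calabi-Yau manifolds, where the class does not move at all. Any compatible metric can be changed inside an arbitrarily small ball so that the flow becomes singular at an arbitrarily small time. The singularity is of type II, is caused by the collapse of an isotropic $2$-sphere, and is modeled on the product of the Eguchi-Hanson space with a euclidean space.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The K\"ahler-Ricci flow was extended to almost-K\"ahler manifolds $(M,\omega,g,J)$ by Streets and Tian in \cite{ST}. Their {\it symplectic curvature flow} (SCF) is the system
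\begin{equation}\label{SCF}
\left\{\begin{array}{l}
\partial_t\omega=-2p, \\ \\
\partial_t g=-2p^{c}(\cdot,J\cdot)-2\ricci^{ac},
\end{array}\right.
\end{equation}
in which $p$ and $\ricci$ stand for the Chern-Ricci form and the Ricci tensor, and the superscripts $c$ and $ac$ for the $J$-invariant and anti-$J$-invariant parts. If $M$ is compact, then each initial structure generates a unique solution on a maximal interval $[0,T_+)$ (see \cite{ST}).

The first thing one needs to know in order to apply the flow to symplectic topology is what determines $T_+$. The class of the solution is $[\omega(t)]=[\omega]-4\pi t\,c_1(M,\omega)$, and it has to stay in the open cone $\cca\subset H^2(M,\RR)$ of classes of symplectic forms. Thus
$$
T_+\leq T_*(\omega):=\sup\{ t>0 : [\omega]-4\pi t'c_1(M,\omega)\in\cca \;\mbox{ for all }\; t'\in[0,t]\}.
$$
The number $T_*(\omega)$ is positive and does not depend on the metric. For the K\"ahler-Ricci flow, the analogous bound given by the K\"ahler cone is an equality, by a theorem of Tian and Zhang \cite{TZ}. Streets and Tian conjectured that $T_+=T_*(\omega)$ as well (see \cite[Section 10]{ST} and \cite[Section 4]{P}). In other words, every singularity should have a cohomological explanation, and every solution with $c_1=0$ should be immortal.

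Much of the available evidence comes from locally homogeneous manifolds. Pook \cite{P} verified the prediction for invariant structures on several nilmanifolds, solitons were studied in \cite{F,L}, and Lauret and Will \cite[Theorem 1.1]{LW} proved immortality for a large class of almost abelian solvmanifolds. Finite time singularities were also found in \cite[Theorem 1.2]{LW}, but they live on a non-unimodular Lie group, which has no compact quotient, so they do not conflict with the conjecture. We refer to \cite{Sm} for the stability of K\"ahler-Einstein structures and to \cite{Ba} for static solutions.

\subsection{Singularities}
Our main result is that, from dimension six on, singularities can be created locally on any symplectic manifold.

\begin{theorem}\label{main}
Let $(M,\omega_*,g_*)$ be a compact almost-K\"ahler manifold of dimension $2n\geq 6$ and let $B\subset M$ be a nonempty open subset. For any sufficiently large integer $q$ there exists $T_0>0$ with the following property. For each $T\in(0,T_0)$ there is a metric $g$, compatible with $\omega_*$ and equal to $g_*$ outside $B$, such that the SCF-solution $(\omega(t),g(t))$ starting at $(\omega_*,g)$ satisfies:
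\begin{itemize}
\item[(i)] $T_+=T$.
\item[(ii)] For some $C>0$ and all $t$ close to $T$,
$$
C^{-1}(T-t)^{-q-1}\leq\max_M|\Riem(g(t))|\leq C(T-t)^{-q-1}.
$$
\item[(iii)] There are $t_i\to T$ and $c_i\to\infty$ such that $(M,c_i\omega(t_i),c_ig(t_i))$ converges in the pointed $C^2$ sense to $T^*S^2\times\CC^{n-2}$, where $T^*S^2$ carries its canonical symplectic form and an Eguchi-Hanson metric.
\end{itemize}
\end{theorem}

By taking $T<T_*(\omega_*)$, we obtain the following.

\begin{corollary}\label{cor}
The conjecture of Streets and Tian is false on every compact symplectic manifold $(M,\omega)$ of dimension at least $6$. The infimum of $T_+$ over the metrics compatible with $\omega$ is zero, even when $c_1(M,\omega)$ is a nonpositive multiple of $[\omega]$, in which case $T_*(\omega)=\infty$.
\end{corollary}

One may take as $(M,\omega_*,g_*)$ a flat torus, a Calabi-Yau threefold, or a compact quotient of dimension $\geq 6$ of any of the immortal examples in \cite{LW,P}. In each case, long-time existence is destroyed by changing the initial metric in a small ball.

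\begin{remark}
The conjecture in dimension $4$ is not settled here; our construction needs the euclidean factor. The initial metrics are found by adjusting finitely many parameters, and we do not claim that these singularities are stable.
\end{remark}

\subsection{The construction}
Let $d:=2n-4$. Any Darboux ball contains an isotropic $2$-sphere with a neighborhood modeled on $T^*S^2\times\RR^d$. The canonical symplectic form of $T^*S^2$ is compatible with a family of Eguchi-Hanson metrics $g_\zeta$ depending on a nonzero complex number $\zeta$, which is essentially the period of the holomorphic volume form (cf.\ \cite{K}). The zero section has area $4\pi|\zeta|$. Since it is Lagrangian, it can shrink without any effect on the symplectic class.

We let $\zeta$ depend on $y\in\RR^d$ and on time. If $\zeta$ varies slowly on the length scale $|\zeta|^{1/2}$, then the SCF reduces, to leading order, to the linear heat equation $\partial_t\zeta=\Delta\zeta$ (Lemma \ref{proj}). A complex-valued solution to the heat equation, unlike a positive one, can acquire a zero in finite time. Moreover, it can vanish there to such a high order that the approximation improves as the zero is approached (Lemma \ref{zeta}). In Section \ref{mod-sec}, we perturb this approximate solution into an exact one.

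Several ingredients come from earlier work. The description of slowly varying hyperk\"ahler fibers by an equation for their periods appears in Donaldson's work \cite{D} on $G_2$-structures. Parabolic gluing of Eguchi-Hanson metrics with a time-dependent scale, based on blow-up arguments and Liouville theorems, was developed for ancient and immortal Ricci flows by Brendle and Kapouleas \cite{BK} and by Deruelle and Ozuch \cite{DO}. Eguchi-Hanson singularities of noncompact Ricci flows were found by Appleton \cite{A}. The removal of finitely many unstable modes by a degree argument follows Vel\'azquez \cite{V} and Stolarski \cite{S}.

\section{Preliminaries and notation}\label{pre-sec}

A {\it pair} consists of a $2$-form and a symmetric $2$-tensor. We write $\Phi=(\omega,g)$, with $\omega=g(J\cdot,\cdot)$ in the compatible case, and denote by $D$ the Levi-Civita connection and by $\Delta=-D^*D$ the rough Laplacian. A pair $(\phi,k)$ is tangent to the set of compatible pairs if and only if
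\begin{equation}\label{compat}
\phi^c=k^c(J\cdot,\cdot).
\end{equation}
If $\omega$ is nondegenerate, $G$ is any metric and $\omega=G(S\cdot,\cdot)$, then
$$
\Pol(\omega,G):=\left(\omega,\, G((-S^2)^{1/2}\cdot,\cdot)\right)
$$
defines a smooth pointwise retraction onto the set of compatible pairs. The parabolic H\"older norm $C^{\beta,\beta/2}$ is denoted by $\|\cdot\|_\beta$, and we fix $\alpha:=1/10$. For Schauder theory, we refer to \cite{Kr}.

\subsection{DeTurck gauge}
It is proved in \cite[Section 3]{ST} that any almost-K\"ahler structure satisfies
$$
2p=2\ricci^c(J\cdot,\cdot)-\Delta\omega+D\omega*D\omega, \qquad (\Delta\omega)^c=D\omega*D\omega.
$$
Hence \eqref{SCF} can be written as $\partial_t\Phi=\sca(\Phi)$, where
\begin{equation}\label{S}
\sca(\Phi):=\big(\Delta\omega-\omega(\Ricci\cdot,\cdot)-\omega(\cdot,\Ricci\cdot)+Q_1,\; -2\ricci+Q_2\big).
\end{equation}
Here $\Ricci$ is the Ricci operator, $Q_1$ and $Q_2$ are natural quadratic expressions in $D\omega$, and $Q_2$ is $J$-invariant when $\Phi$ is almost-K\"ahler. We use \eqref{S} to define $\sca$ for any $2$-form and any metric.

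Given a family of reference metrics $\ol g(t)$, let $W^c:=g^{ab}(\Gamma_{ab}^c-\ol\Gamma_{ab}^c)$ and consider
\begin{equation}\label{DT}
\partial_t\Phi=\sca(\Phi)+\lca_W\Phi.
\end{equation}
In local coordinates, the right-hand side has the form
\begin{equation}\label{quasi}
g^{ab}\partial_a\partial_b\Phi+F(\Phi,\partial\Phi,\ol g,\partial\ol g,\partial^2\ol g)
\end{equation}
with $F$ smooth. For $g$, this is DeTurck's computation. In the equation for $\omega$, second derivatives of $g$ only enter through $\partial_bW^c-\Ricci_b^c-g^{ae}\partial_a\Gamma^c_{be}$, and they cancel because
$$
\Ricci_b^c=g^{ae}(\partial_b\Gamma^c_{ae}-\partial_a\Gamma^c_{be})+\Gamma*\Gamma.
$$
If we linearize at a Ricci-flat K\"ahler structure with $g=\ol g$, then all that survives of this cancellation is the variation of $g^{ae}$ in $\Ricci$. The linearization of \eqref{DT} is therefore
\begin{equation}\label{lin}
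\partial_t\phi=\Delta\phi+2(\Ro k)^c(J\cdot,\cdot), \qquad \partial_tk=Lk:=\Delta k+2\Ro k,
\end{equation}
where $L$ is the Lichnerowicz Laplacian. Recall that the curvature action $\Ro$ preserves the splitting $k=k^c+k^{ac}$ on a K\"ahler manifold.

\begin{lemma}\label{gauge}
A smooth solution to \eqref{DT} on a compact manifold which is initially almost-K\"ahler remains so, and its pull-back by the flow of $-W$ is a SCF-solution.
\end{lemma}

\begin{proof}
Assume that $\Phi(t_0)$ is almost-K\"ahler. Take the SCF-solution starting there, and push it forward by the harmonic map heat flow into $(M,\ol g(t))$ which starts at the identity. For a short time this gives an almost-K\"ahler solution to \eqref{DT}, which equals $\Phi$ by uniqueness for \eqref{quasi}. Since being almost-K\"ahler is a closed condition, the lemma follows.
\end{proof}

\subsection{The heat equation on a flat cone}\label{flat-sec}
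Let $Y:=(\CC^2/\pm1)\times\RR^d$, with its flat K\"ahler structure. Pairs on $Y$ will be viewed as invariant pairs on $\RR^{2n}$. For $(z,y)\in Y$ and $t\leq0$, we set
\begin{equation}\label{rho}
x:=\tfrac14|z|^2, \qquad \sigma:=(|y|^2-t)^{1/2}, \qquad \rho:=(x+\sigma^2)^{1/2}.
\end{equation}
A pair $(\phi,k)$ is called {\it admissible} if it satisfies \eqref{compat} and $d\phi=0$.

Fix a non-integer $m>1$. Let $\pca$ be the space of admissible polynomial pairs on $Y$ of degree $<m-1$, and choose a degree-preserving projection of the space of all polynomial pairs onto $\pca$. For $t<0$, we define $\Pi_tu\in\pca$ as the projection of the Taylor polynomial of $e^{-t\Delta}u$ at the origin. Its coefficients are integrals of $u$ against polynomials times a Gaussian.

\begin{lemma}\label{flat}
Let $u$ be a solution to the heat equation on $\{x>0\}\times I$, where $I\subset(-\infty,0)$ is an interval with $\sup I=\tau$.
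\begin{itemize}
\item[(i)] If $\inf I=-\infty$ and $|u|\leq Cx^{-1/2}$, then $u=0$.
\item[(ii)] Assume that $u$ is admissible, $|u|\leq C\rho^mx^{-1/2}$, and either $\tau=0$, or $\tau\in I$ and $\Pi_\tau u(\tau)=0$. Then $\Pi_tu(t)=0$ for all $t\in I$. If in addition $\inf I=-\infty$, then $u=0$.
\item[(iii)] There is a vector space $\vca$ of smooth admissible pairs $(d\beta,k)$, with $\beta$ and $k$ compactly supported in $\{x>0\}$, such that $\Pi_{-1}:\vca\to\pca$ is an isomorphism.
\end{itemize}
\end{lemma}

\begin{proof}
The set $\{x=0\}$ has codimension $4$ and $u=O(|z|^{-1})$. By a cutoff argument, the heat equation, and the equation $d\phi=0$ in part (ii), hold on $\RR^{2n}$ in the sense of distributions. Thus $v:=e^{-t\Delta}u(t)$ does not depend on $t$, and the heat kernel gives
$$
|\nabla^jv|\leq C_j|t|^{(m-1-j)/2} \qquad\mbox{on}\quad \{x+|y|^2\leq|t|\}, \qquad\forall t\in I,
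$$
where $m$ is to be replaced by $0$ in part (i). If $\tau=0$, we let $t\to0$ and obtain that $v$ vanishes at the origin to all orders $j<m-1$. The first claim in (ii) follows. If $\inf I=-\infty$, we let $t\to-\infty$. This gives $v=0$ in (i). In (ii) it gives $v\in\pca$, so $v=\Pi_tu(t)=0$. Since the heat semigroup is injective on tempered distributions, $u=0$.

To prove (iii), take $v\in\pca$ and write $e^{-\Delta}v\in\pca$ as $(d\beta,k)$, with $\beta$ polynomial and invariant. Choose cutoff functions $\chi_j$ exhausting $\{x>0\}$ such that $|d\chi_j|\leq C(1+x^{-1/2})$. The pairs
$$
u_j:=\big(d(\chi_j\beta),\;\chi_jk^{ac}+(d(\chi_j\beta))^c(\cdot,J\cdot)\big)
$$
are admissible, and $\Pi_{-1}u_j\to v$ by dominated convergence. The image under $\Pi_{-1}$ of the space of all pairs as in (iii) is therefore dense in $\pca$, and hence equal to $\pca$.
\end{proof}

\begin{remark}\label{scalar}
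For a non-integer $m'>0$, the same proof gives (ii) and (iii) for complex-valued functions on $\RR^d$, with the bound $|u|\leq C\sigma^{m'}$ and no admissibility condition. We denote the corresponding objects by $\pca'$ (the polynomials of degree $<m'$), $\Pi'_t$ and $\vca'\subset C_c^\infty(\RR^d,\CC)$.
\end{remark}

\section{Eguchi-Hanson metrics}\label{EH-sec}

Let $X:=T^*S^2$ with its canonical symplectic form $\omega_X$, where $S^2$ is the unit sphere, and let $x$ be the length of a covector. In terms of the Levi-Civita splitting of $TX$, the Eguchi-Hanson metrics \cite{EH} are given by
$$
g_s:=H\,g_{S^2}\oplus H^{-1}g_{\rm fiber}, \qquad H:=(x^2+s^2)^{1/2}, \qquad s>0.
$$
(The usual radial coordinate is $2\sqrt H$.) They are hyperk\"ahler, and $\omega_X$ is one of their K\"ahler forms. For $s=0$ we obtain, on $\{x>0\}$, the flat cone $\CC^2/\pm1$, with $x$ as in \eqref{rho}. The dilation of the fibers by $c>0$ pulls $(\omega_X,g_{cs})$ back to $c\,(\omega_X,g_s)$.

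\subsection{A complex parameter}
Let $V_f:=J\nabla f$ denote the Hamiltonian field of a function $f$, so $\iota_{V_f}\omega_X=-df$. The fields attached to functions of $x$ commute with each other. Let $\psi$ be the time-$\theta$ flow of $V_H$ and define
$$
g_\zeta:=\psi^*g_s, \qquad \zeta=\zeta_1+\sqrt{-1}\,\zeta_2:=se^{\sqrt{-1}\,\theta}.
$$
The parameter $\zeta$ lives in the universal cover of $\CC\setminus\{0\}$, and $\theta$ will always stay in a bounded interval. Every $g_\zeta$ is compatible with $\omega_X$, so they all have the same volume form. We also define
$$
A=A_1d\zeta_1+A_2d\zeta_2:=\frac{\theta s}{H}\,ds, \qquad \dca_a:=\frac{\partial}{\partial\zeta_a}-\lca_{V_{A_a}}, \qquad Z_a:=\dca_ag_\zeta, \qquad a=1,2.
$$
Note that $V_H=(x/H)V_x$, where $V_x$ is a Killing field of the flat metric $g_0$ and $x/H=1+O(s^2/x^2)$. Together with scaling, this gives
\begin{equation}\label{decay}
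\begin{array}{c}
|D^j(g_\zeta-g_0)|\leq Cs^2H^{-2-j/2} \quad\mbox{on}\;\{x\geq s\}, \\ \\
|D^j\partial_\zeta^{l+1}g_\zeta|+|D^j\partial_\zeta^lZ_a|\leq Cs^{1-l}H^{-2-j/2}, \qquad |D^j\partial_\zeta^lA_a|\leq Cs^{1-l}H^{-1-j/2}.
\end{array}
\end{equation}

\begin{lemma}\label{Z}
The following holds with respect to $g_\zeta$.
\begin{itemize}
\item[(i)] $Z_a$ is anti-$J$-invariant (hence traceless), $\dv Z_a=0$ and $LZ_a=0$.
\item[(ii)] $\int_X\la Z_a,Z_b\ra=c_0\delta_{ab}$, where $c_0>0$ does not depend on $\zeta$.
\item[(iii)] $\int_X\la\dca_aZ_b,Z_c\ra=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\partial_sH=s/H$, the components of $Z$ in polar coordinates are
$$
Z_s=\psi^*\partial_sg_s, \qquad Z_\theta=\psi^*\lca_{V_H}g_s.
$$
Both are anti-$J$-invariant, as they are variations through metrics compatible with $\omega_X$. The dilations are generated by $\nabla H$, so $s\,\partial_sg_s=g_s-2\Hess H$. It follows that $\Delta H=2$ and $s\,\partial_sg_s=-2(\Hess H)^{ac}$. Hence $\dv Z_s=0$, because $\dv\Hess H=d\Delta H=0$. As operators,
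$$
\lca_{V_H}g_s=[J,\Hess H]=2J(\Hess H)^{ac},
$$
which gives $Z_\theta=-sJZ_s$. Thus $Z_\theta$ is also divergence-free. Being traceless and divergence-free infinitesimal Ricci-flat deformations, both tensors lie in the kernel of $L$. Moreover, $Z_s$ and $Z_\theta/s$ are pointwise orthogonal and of equal norm, and $\int_X|Z_s|^2$ is independent of $s$ by scaling. This proves (i) and (ii).

Let $\gamma_{abc}$ be the integral in (iii). It is symmetric in $a,b$, since $\dca_aZ_b-\dca_bZ_a$ is a Lie derivative of $g_\zeta$ and $\dv Z_c=0$. By differentiating (ii) we get
$$
\gamma_{abc}+\gamma_{acb}=2\int_X\tr(Z_aZ_bZ_c)=0,
$$
as $Z_aZ_bZ_c$ anti-commutes with $J$. These two symmetries force $\gamma=0$. All integrations by parts are justified by \eqref{decay}.
\end{proof}

\subsection{A Liouville theorem}

\begin{lemma}\label{liouville}
Let $u=(\phi,k)$ be a solution to \eqref{lin} on $(X,\omega_X,g_\zeta)\times\RR^d$ for $t\leq0$, which satisfies \eqref{compat} and $|u|\leq CH^{-1/2}$. Assume that, for all $(y,t)$,
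$$
\int_{S^2\times\{y\}}\phi=0, \qquad \int_{X\times\{y\}}\la k,Z_a\ra=0, \qquad a=1,2.
$$
Then $u=0$.
\end{lemma}

\begin{proof}
We first claim that a closed anti-self-dual form $\mu=O(H^{-1/2})$ on $X$ is determined by $\int_{S^2}\mu$. Such a form is harmonic, so by \eqref{decay} the euclidean Laplacian of its components on the end of $X$ is $O(|z|^{-7})$. Hence $\mu=|z|^{-2}\mu_0+O(|z|^{-3})$, with the corresponding estimates for derivatives, where $\mu_0$ is a constant form. Closedness gives $\mu_0=0$. If $\int_{S^2}\mu=0$, then $\mu$ is exact. By integrating from infinity and using that $H^1(\RR P^3,\RR)=0$, we find a primitive which is $O(|z|^{-2})$. Stokes' theorem now yields $\int|\mu|^2=-\int\mu\wedge\mu=0$, as claimed.

Secondly, any ancient solution $v=O(H^{-1/2})$ to $\partial_tv=\Delta v$ on $X\times\RR^d$ vanishes. Indeed, $|v|$ is a bounded subsolution, so $|v|\leq Ce^{t'\Delta}H^{-1/2}$ for all $t'>0$, and this tends to $0$ as $t'\to\infty$. This applies to $\phi^{ac}$, to $\tr k$, and to all the components of $u$ having an index in $\RR^d$.

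If $I_1=J,I_2,I_3$ are the parallel complex structures of $X$, we can therefore write $k=\sum\mu_j(I_j\cdot,\cdot)$, where the $\mu_j(y,t)$ are anti-self-dual forms on $X$. Under this parallel identification, the Lichnerowicz Laplacian of $X$ acts on each $\mu_j$ as $-(dd^*+d^*d)$. Since $X$ is Ricci-flat, the $1$-forms $d_X^*\mu_j$ solve $\partial_tv=\Delta v$. They are $O(H^{-1/2})$ by interior estimates, so they vanish and each $\mu_j(y,t)$ is closed.

By \eqref{compat}, $\phi=-\mu_1$, and so $\phi=\mu_1=0$ by the claim. The claim also shows that $k(y,t)$ belongs to a fixed space of dimension at most $2$. The same reasoning, applied to the static solutions $(0,Z_a)$, shows that this space contains $Z_1$ and $Z_2$. The orthogonality condition now gives $k=0$.
\end{proof}

\section{Approximate solutions}\label{app-sec}

From now on, time runs over $[-T,0)$, so the singularity will occur at $t=0$.

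\subsection{A solution to the heat equation}
Consider the polynomials $P_j:=e^{t\Delta}|y|^{2j}$ on $\RR^d\times\RR$, which are parabolically homogeneous of degree $2j$, and set
$$
\zeta_0:=P_q+\sqrt{-1}\,P_{q+1}.
$$

\begin{lemma}\label{zeta}
The function $\zeta_0$ solves the heat equation. On $\{t\leq0,\;0<\sigma\leq1\}$, it has a bounded continuous argument and
\begin{equation}\label{size}
C^{-1}\sigma^{2q+2}\leq|\zeta_0|\leq C\sigma^{2q}.
\end{equation}
Moreover, there exists $y_*\in\RR^d$ such that $|\zeta_0(\sqrt{-t}\,y_*,t)|$ is a constant multiple of $|t|^{q+1}$.
\end{lemma}

\begin{proof}
Suppose that $P_q$ and $P_{q+1}$ vanish at $(y,t)\ne(0,0)$, $t\leq 0$. Then $y\ne0$ and $t\ne0$. Since $\partial_tP_{q+1}$ is a multiple of $P_q$, Euler's identity
$$
y\cdot\nabla P_{q+1}+2t\,\Delta P_{q+1}=(2q+2)P_{q+1}
$$
implies that the radial derivative of $P_{q+1}$ vanishes there too. The identity is a second order linear ODE in $|y|$, so $P_{q+1}(\cdot,t)\equiv0$, which is absurd. Thus \eqref{size} follows by homogeneity.

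The domain is simply connected, and $\zeta_0$ lies in the same quadrant as the scale-invariant function $\sigma^{-2q}P_q+\sqrt{-1}\,\sigma^{-2q-2}P_{q+1}$, so its argument is bounded. Finally, $P_q(\cdot,-1)$ has a zero $y_*$, as its Gaussian average is $P_q(0,0)=0$.
\end{proof}

We define
$$
\ep:=\sigma^q, \qquad m:=\lfloor 2.9\,q\rfloor+\unm, \qquad m':=\lfloor 2.5\,q\rfloor+\unm,
$$
and use these values of $m,m'$ in Section \ref{flat-sec}. We write $u\prec v$ if $|u|\leq C\sigma^{-N}v$ for an exponent $N$ {\it which does not depend on $q$}. Constants $C$ may depend on $q$ and on the fixed geometric data, but never on $T$ or on the solution under consideration. Up to such factors, $|\zeta_0|$, $\sigma^m$ and $\sigma^{m'}$ have size $\ep^2$, $\ep^{2.9}$ and $\ep^{2.5}$, respectively. Only finitely many exponents $N$ will occur, and $q$ is taken larger than $100N$ for all of them. Consequently, $u\prec\ep^a$ implies that $u=o(\ep^{a-0.01})$ as $\sigma\to0$.

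\subsection{The almost-K\"ahler structures}
Take a small round $2$-sphere in a Lagrangian plane $\RR^n$ of a Darboux chart contained in $B$. It has a neighborhood $S^2\times\RR^{n-2}$ in that plane. By passing to cotangent bundles, we identify an open subset of $(B,\omega_*)$ with
$$
U:=\{x<3\delta^2,\;|y|<3\delta\}\subset X\times\RR^d,
$$
for any small $\delta>0$. We always assume that $T<\delta^2$. On $U\times[-T,0)$, we use the functions in \eqref{rho} together with
$$
r:=(x^2+|\zeta_0|^2)^{1/4}, \qquad w:=\rho^m/r.
$$
Outside $U$, we put $r=\rho=\delta$ and $w=\delta^{m-1}$. The function $r$ is the local length scale, and $w$ will bound the distance between the exact and the approximate solutions. By \eqref{size}, $w\leq C\rho^{m-q-1}$, and
\begin{equation}\label{int}
\ep\prec r, \qquad \int_Xr^{-j}\prec\ep^{4-j}, \quad j>4.
\end{equation}

We view $\{|y|\leq3\delta\}$ as a subset of the flat torus $\TT:=\RR^d/\ZZ^d$, and extend $\sigma$ smoothly and positively to the rest of $\TT\times[-\delta^2,0]$. Let $\tau\in[-T,0)$ and let $\xi:\TT\times[-T,\tau]\to\CC$ be a smooth function such that
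\begin{equation}\label{xi}
\|\xi\|:=\sup\sigma^{-m'}|\xi|+\|\ep^{-9/4}\xi\|_{2+\alpha}+\|\ep^{-1}\xi\|_{3+\alpha}\leq1.
\end{equation}
We set $\zeta:=\zeta_0+\xi$. For $\delta$ small, $\zeta/\zeta_0$ is close to $1$ on $U$, so $\theta=\arg\zeta$ is bounded and $\sqrt H$ is comparable to $r$. Furthermore,
\begin{equation}\label{slow}
|\nabla\zeta|\leq C\sigma^{-3}|\zeta|, \qquad |\partial_t\zeta|\leq C\sigma^{-4}|\zeta|,
\end{equation}
and on parabolic cylinders of radius $\sigma/10$,
\begin{equation}\label{jets}
\|\zeta\|_{2+\alpha}\prec\ep^2, \qquad \|\zeta\|_{3+\alpha}\prec\ep.
\end{equation}

By substituting $\zeta=\zeta(y,t)$, we regard $A$ as a $1$-form $\sum A_{(j)}dy^j$ on $U$. Let $G$ be the metric which restricts to $g_{\zeta(y,t)}$ on each fiber $X\times\{y\}$, and for which the fields
$$
e_j:=\partial/\partial y^j-V_{A_{(j)}}
$$
are orthonormal and orthogonal to the fibers. Let $G_0$ be the flat metric of $Y$. Fix a smooth function $\chi:\RR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put
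$$
\eta:=\chi(x/\delta^2)\chi(|y|/\delta), \qquad \eta_1:=\chi(x/\sigma^8), \qquad \eta_2:=\chi(4x/\sigma^8).
$$
The approximate solution attached to $\xi$ is
$$
\ol\Phi=(\ol\omega,\ol g):=\Pol\big(\omega_*+d(\eta\eta_1A),\;\;\eta\eta_1G+\eta(1-\eta_1)G_0+(1-\eta)g_*\big).
$$
By \eqref{decay}, $d(\eta\eta_1A)\prec\ep$ with respect to the $\omega_*$-compatible metric $g_\zeta+|dy|^2$, with a constant independent of $\delta$. We now fix $\delta$ so small that this form and $w$ are both bounded by $1/10$. Then $\ol\Phi(t)$ is an almost-K\"ahler structure on $M$.

On the region $\eta=\eta_1=1$, the fields $e_j$ are also $\ol\omega$-orthogonal to the fibers, and
\begin{equation}\label{hor}
\ol\omega(e_j,e_l)=\left(\omega_{\RR^d}-H^{-1}d\zeta_1\wedge d\zeta_2\right)(\partial/\partial y^j,\partial/\partial y^l).
\end{equation}
Thus $\Pol$ only changes the horizontal block of $G$ there, and the fibers are almost-complex submanifolds with induced structure $(\omega_X,g_\zeta)$.

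\subsection{Error estimates}
Let $o$ be a point of $U\times[-T,\tau]$ with coordinates $(y_0,t_0)$ in $\RR^d\times\RR$. The {\it frozen structure} at $o$ is the Ricci-flat K\"ahler product
$$
\Phi_o:=(\omega_*,g_o), \qquad g_o:=g_{\zeta(y_0,t_0)}+|dy|^2.
$$
We denote by $\|\cdot\|_{\beta,o}$ the scale-invariant H\"older norm on the backward parabolic cylinder centered at $o$ of radius $c\,r(o)$, truncated at $t=-T$, where $c>0$ is small and fixed. It is computed with $g_o$ if $\rho(o)\leq\delta/2$, and with $g_*$ otherwise. After rescaling, these cylinders have uniformly bounded geometry, and $r$, $\rho$, $w$ vary on them by bounded factors.

Consider the error $E:=\partial_t\ol\Phi-\sca(\ol\Phi)$. On $\{\rho\geq\delta/2\}$, the norms $\|\ol\Phi\|_{2+\alpha,o}$ and $\|E\|_{\alpha,o}$ are bounded. If $\rho(o)\leq\delta/2$, then either $\ol\Phi$ is the flat structure on the whole cylinder, or $r(o)\leq C\sigma^4$.

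\begin{lemma}\label{error}
If $\rho(o)\leq\delta/2$ and $r(o)\leq C\sigma^4$, then
$$
\|\ol\Phi-\Phi_o\|_{2+\alpha,o}\prec\ep, \qquad \|\ol g-G\|_{2+\alpha,o}+r^2\|E\|_{\alpha,o}\prec\ep^3/r.
$$
In particular, $r^2\|E\|_{\alpha,o}/w$ is bounded on $M\times[-T,\tau]$ and tends to $0$ uniformly as $\rho(o)\to0$.
\end{lemma}

\begin{proof}
By \eqref{slow}, $\zeta/\zeta(y_0,t_0)=1+O(\sigma)$ on the cylinder. Assume first that $\eta_1=1$ on it. Then
$$
\ol\Phi=(\omega_*,g_\zeta+|dy|^2)+\Lambda_1+\Lambda_2,
$$
where
$$
\Lambda_1:=\sum_j\left(d_XA_{(j)}\wedge dy^j,\;V_{A_{(j)}}^\flat\otimes dy^j+dy^j\otimes V_{A_{(j)}}^\flat\right)
$$
is linear in $\nabla\zeta$ and, by \eqref{hor}, $\Lambda_2$ is at least quadratic in $\nabla\zeta$ and of size $O(|\nabla\zeta|^2r^{-2})$. Let $\partial$ stand for a derivative in $y$, and $\partial^2$ for a second derivative in $y$ or for $\partial_t$. A derivative of $\zeta$ of parabolic order three occurs at most once in each term of $\partial^2\Lambda_1$ and $\partial^2\Lambda_2$. Hence \eqref{decay} and \eqref{jets} give
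\begin{equation}\label{table}
\begin{array}{ll}
\partial g_\zeta\prec\ep^4r^{-4}, & \partial^2g_\zeta\prec\ep^4r^{-4}, \\
\Lambda_1,\;\partial\Lambda_1\prec\ep^4r^{-3}, \qquad & \partial^2\Lambda_1\prec\ep^3r^{-3}, \\
\Lambda_2,\;\partial\Lambda_2\prec\ep^4r^{-2}, & \partial^2\Lambda_2\prec\ep^3r^{-2}.
\end{array}
\end{equation}
These bounds hold in the norm $\|\cdot\|_{\alpha,o}$, and each derivative along $X$ costs a factor $r^{-1}$. The tensor $\ol g-G$ obeys the same bounds as $\Lambda_2$.

Define the time-independent pair
$$
\Phi':=\Big(0,\sum_j(y-y_0)^j\,\partial_jg_\zeta\Big)+\Lambda_1,
$$
with $\partial_jg_\zeta$ and $\Lambda_1$ evaluated at $(y_0,t_0)$, and let $\Phi'':=\ol\Phi-\Phi_o-\Phi'$. By Taylor's formula, \eqref{table} and $\ep\prec r$,
$$
\|\Phi'\|_{2+\alpha,o}\prec\ep^4r^{-3}, \qquad \|\Phi''\|_{2+\alpha,o}+\|\ol g-G\|_{2+\alpha,o}\prec\ep^3/r.
$$
It follows from the definition of $Z_a$ that
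$$
\Phi'=\lca_V\Phi_o+(0,k), \qquad V:=\sum_j(y-y_0)^jV_{A_{(j)}}, \qquad k:=\sum_{j,a}(y-y_0)^j\,\partial_j\zeta_a\,Z_a,
$$
again with coefficients evaluated at $(y_0,t_0)$. The linearization of $\sca$ at $\Phi_o$ kills the first summand, because $\sca(\Phi_o)=0$. It also kills the second one. Indeed, by Lemma \ref{Z}, (i), $k$ is traceless and divergence-free, so the linearization of $W$ vanishes, and $(0,k)$ is a static solution to \eqref{lin}. Therefore,
$$
r^2\|E\|_{\alpha,o}\leq C\left(\|\Phi'\|_{2+\alpha,o}^2+\|\Phi''\|_{2+\alpha,o}\right)\prec\ep^3/r.
$$

If the cylinder meets $\{x\geq\sigma^8\}$, then $r^{-1}\prec1$. By \eqref{decay} and \eqref{jets}, each of $\ol\Phi$, $\Phi_o$ and $(\omega_*,G)$ differs from the flat structure by a pair of norm $\|\cdot\|_{2+\alpha,o}\prec\ep^3$, and the estimates follow at once. The last assertion holds because $\ep^{2.9}/r\prec w$.
\end{proof}

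The bound on $E$ does not use that $\zeta_0$ solves the heat equation. That equation comes from the component of the error along the tensors $Z_c$. In integrals over $X$, tensors are restricted to the fiber $X\times\{y\}$ and paired by using $g_\zeta$.

\begin{lemma}\label{proj}
For $|y|\leq\delta$ and $c=1,2$,
$$
\int_X\eta_2\,\la\partial_tg_\zeta+2\ricci(G),Z_c\ra-c_0\,(\partial_t-\Delta)\zeta_c\prec\ep^4.
$$
\end{lemma}

\begin{proof}
The metric $G$, which makes sense on the entire fibers, is a Riemannian submersion over a flat base. The derivative of the fiber metric along $e_j$ is $K_j=\sum_a\partial_j\zeta_a\,Z_a$, so the fibers are minimal. They are also Ricci-flat, and O'Neill's formula \cite[Proposition 9.36]{Be} gives, on vertical vectors,
$$
2\ricci(G)=-\sum_j\left(\lca_{e_j}K_j-K_j^2\right)+\unm\sum_{j,l}[e_j,e_l]^\flat\otimes[e_j,e_l]^\flat.
$$
We have that
\begin{align*}
\sum_j\lca_{e_j}K_j &=\sum_a\Delta\zeta_a\,Z_a+\sum_{a,b}\la\nabla\zeta_a,\nabla\zeta_b\ra\,\dca_aZ_b, \\
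\partial_tg_\zeta &=\sum_a\partial_t\zeta_a\,(Z_a+\lca_{V_{A_a}}g_\zeta).
\end{align*}
We first integrate against $Z_c$ without the cutoff. The tensor $K_j^2$ is $J$-invariant, and thus pointwise orthogonal to $Z_c$. The terms $\lca_{V_{A_a}}g_\zeta$ and $\dca_aZ_b$ do not contribute by Lemma \ref{Z}, and the terms $Z_a$ contribute $c_0(\partial_t-\Delta)\zeta_c$. Since $[e_j,e_l]\prec\ep^4r^{-3}$ and $Z_c\prec\ep^2r^{-4}$, the brackets contribute $\prec\ep^4$ by \eqref{int}. Finally, the whole integrand is $\prec\ep^6r^{-8}$, so inserting $\eta_2$ changes the integral by $\prec\ep^6$.
\end{proof}

\section{The modulated flow}\label{mod-sec}

We now look for a solution $\Phi$ to \eqref{DT}, with reference metric $\ol g$, such that
$$
h:=\Phi-\ol\Phi
$$
is bounded by $w$. The flow does not damp the component of $h$ along $Z_1,Z_2$, so we transfer that component to $\zeta$.

\subsection{The coupled system}
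For $|y|\leq\delta$, define $b=b_1+\sqrt{-1}\,b_2$ by
$$
b_c(y,t):=\int_X\eta_2\,\la g-g_\zeta,Z_c\ra,
$$
and consider the following system for $\Phi$ on $M$ and $\xi$ on $\TT$:
\begin{equation}\label{sys}
\left\{\begin{array}{l}
\partial_t\Phi=\sca(\Phi)+\lca_W\Phi, \\ \\
\partial_t\xi-\Delta\xi=f:=\chi(2|y|/\delta)\,\ep^{-2}\,b.
\end{array}\right.
\end{equation}
The source $f$ involves no derivatives of $\Phi$ or $\xi$, while the first equation has the form \eqref{quasi} and involves at most three spatial derivatives of $\xi$. If $\Phi$ and $\xi$ are given in $C^{1+\alpha}$, then the second equation returns a function in $C^{3+\alpha}$, which is what is needed to solve the first one in $C^{2+\alpha}$. The usual contraction argument, solving the equations in this order, gives short-time existence, uniqueness and continuous dependence on the initial data. By iterating the Schauder estimates, solutions with smooth initial data are smooth, and on compact subintervals of $[-T,0)$, bounds in $C^{2+\alpha}\times C^{3+\alpha}$ imply bounds on all derivatives.

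The initial data depend on $(v,v')\in\vca\times\vca'$, $|v|+|v'|\leq1$ (see Lemma \ref{flat} and Remark \ref{scalar}). We set
$$
\xi(y,-T):=T^{m'/2}v'(y/\sqrt T), \qquad \Phi(-T):=\Pol(\ol\Phi(-T)+v_T),
$$
where $v_T$ has euclidean components $T^{(m-1)/2}v(\cdot/\sqrt T)$. On the support of $v_T$, both $x$ and $\sigma^2$ are comparable to $T$. Hence, for $T$ small, $\ol\Phi(-T)$ is flat there and $\eta_2=0$. Since $v$ is admissible, $\Phi(-T)$ is almost-K\"ahler and
\begin{equation}\label{init}
h(-T)=v_T+O(T^{m-1}|v|^2), \qquad b(\cdot,-T)=0.
\end{equation}
The error term is supported in the support of $v_T$ and does not depend on $v'$, and its estimate holds for all derivatives at the scale $\sqrt T$.

By Lemma \ref{gauge}, $\Phi(t)$ is almost-K\"ahler. The $2$-form part of $h$ is closed and represents a multiple of $c_1(M,\omega_*)$. This class vanishes on the subset $U$ of a Darboux chart, so
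\begin{equation}\label{period}
\int_{S^2\times\{y\}}(\omega-\ol\omega)=0.
\end{equation}

For a solution defined on $[-T,\tau]$, we put
$$
\nca:=|v|+|v'|+\|\xi\|+\sup_{M\times[-T,\tau]}\frac{|h|+r|\ol Dh|+r^2|\ol D^2h|}{w},
$$
where the norms and the connection $\ol D$ are those of $\ol g$, and
$$
\Psi(v,v',\tau):=\big(\Pi_\tau h(\tau),\,\Pi'_\tau\xi(\tau)\big)\in\pca\times\pca'.
$$
In the last formula, $h(\tau)$ is restricted to the flat region $\{2\sigma^8<x<\delta^2,\,|y|<\delta\}$ and $\xi(\tau)$ to $\{|y|<\delta\}$, and both are extended by zero.

\subsection{A priori estimates}

\begin{lemma}\label{schauder}
If $\nca\leq1$, then $\|h\|_{2+\alpha,o}\leq Cw(o)$ at every point $o$.
\end{lemma}

\begin{proof}
Rescale a cylinder around $o$ to unit size. Since $W=0$ for $\Phi=\ol\Phi$, it follows from \eqref{quasi} that
\begin{equation}\label{heq}
\partial_th=g^{ab}\partial_a\partial_bh+F_1\,\partial h+F_0\,h-E,
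\end{equation}
where $F_0,F_1$ are smooth functions of the $1$-jet of $h$ and the $2$-jet of $\ol\Phi$. By Lemma \ref{error} and $\nca\leq1$, we get $|\partial_th|\leq Cw$, and then $\|h\|_{1+\alpha}\leq Cw$ by interpolation. The coefficients of \eqref{heq} are therefore bounded in $C^\alpha$. The lemma follows from the Schauder estimates, Lemma \ref{error} and \eqref{init}.
\end{proof}

The next lemma is the key estimate. The bound on $h$ alone only gives $f\prec\ep^{1.9}$, which is larger than $\zeta$ itself, and we need to gain a factor $\ep$.

\begin{lemma}\label{feedback}
If $\nca\leq1$ and $T$ is small, then
$$
f\prec\ep^{2.9}, \qquad |\nabla f|+|\nabla^2f|+|\partial_tf|\prec\ep^{-0.1}.
$$
\end{lemma}

\begin{proof}
Where $\sigma$ is bounded below, these estimates follow from Lemma \ref{schauder} and \eqref{xi}, so we can assume that $\sigma$ is small. Let $k:=g-G$, which restricts to $g-g_\zeta$ on the fibers. By Lemmas \ref{error} and \ref{schauder},
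$$
\|k\|_{2+\alpha,o}+\|h\|_{2+\alpha,o}\prec\ep^{2.9}/r\prec\ep
$$
on the support of $\eta_2$. By \eqref{decay} and \eqref{jets}, the tensor $\eta_2Z_c$ with its indices raised is $\prec\ep^2r^{-4}$, and so are its derivatives $\nabla_y$, $\nabla_y^2$ and $\partial_t$. By differentiating under the integral sign and using \eqref{int}, we obtain that $|b|+|\nabla b|+|\nabla^2b|+|\partial_tb|\prec\ep^{1.9}$, which proves the second estimate. In the same way,
\begin{equation}\label{b1}
(\partial_t-\Delta)b_c-\int_X\eta_2\,\la(\partial_t-\Delta_y)k,Z_c\ra\prec\ep^{4.9}\int_Xr^{-6}\prec\ep^{2.9}.
\end{equation}

We now fix $(y,t)$ and expand $\partial_tg=-2\ricci(g)+Q_2(\Phi)+\lca_Wg$ along the fiber over $y$. All the points of this fiber have the same frozen metric $g_o$, and the linearization of $-2\ricci$ at $g_o$ is $k\mapsto Lk+\lca_{W'}g_o$, where $W'$ is linear in $Dk$. The pairs $\Phi$, $\ol\Phi$ and $(\omega_*,G)$ differ from $\Phi_o$ by $\prec\ep$ in the norm $\|\cdot\|_{2+\alpha,o}$, and $Q_2$ vanishes to second order at $\Phi_o$. Thus, on vertical vectors,
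$$
(\partial_t-\Delta_y)k=-\big(\partial_tg_\zeta+2\ricci(G)\big)+Q_2(\ol\Phi)+L_Xk+\lca_{W+W'}g_o+\mathcal{R},
$$
where $L_X$ is the Lichnerowicz Laplacian of the fiber and
$$
\mathcal{R}\prec\ep^{3.9}r^{-3}, \qquad W+W'\prec\ep^{2.9}r^{-2}.
$$

We integrate each term against $\eta_2Z_c$. The first one gives $-c_0f_c$ up to an error $\prec\ep^4$, by Lemma \ref{proj} and the identity $(\partial_t-\Delta)\zeta=f$. The second one is $J$-invariant on the fiber and gives $0$. In the third and fourth ones we integrate by parts. As $L_XZ_c=0$ and $\dv Z_c=0$, only terms containing derivatives of $\eta_2$ remain, and these are $\prec\ep^{4.9}$. The last one gives $\prec\ep^{5.9}\int_Xr^{-7}\prec\ep^{2.9}$. Together with \eqref{b1}, this shows that
$$
\left|(\partial_t-\Delta+c_0\ep^{-2})\,b_c\right|\leq C\sigma^{-N}\ep^{2.9}.
$$
On the other hand,
$$
(\partial_t-\Delta+c_0\ep^{-2})(\sigma^{-N}\ep^{4.9})\geq(c_0-C\sigma^{2q-2})\,\sigma^{-N}\ep^{2.9}\geq\tfrac{c_0}{2}\,\sigma^{-N}\ep^{2.9}
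$$
on $\{|y|\leq\delta_1\}$, provided that $\delta_1$ is small and $T\leq\delta_1^2$. The function $b$ vanishes at $t=-T$ and is uniformly bounded on $\{|y|=\delta_1\}$. The maximum principle now gives $b\prec\ep^{4.9}$, concluding the proof.
\end{proof}

\begin{proposition}\label{apriori}
If $T$ is sufficiently small, then any solution on an interval $[-T,\tau]$, $\tau<0$, such that $\nca\leq1$ and $\Psi(v,v',\tau)=0$ satisfies $\nca\leq\unm$.
\end{proposition}

\begin{proof}
Consider a sequence of such solutions with $T_i\to0$. It is enough to prove that $\nca_i\to0$. We pass to subsequences whenever necessary.

\smallskip
\noindent{\it Step 1: $v_i\to0$ and $v_i'\to0$.} Assume that $v_i\to v$ and $\tau_i/T_i\to\tau_\infty\in[-1,0]$. Rescale space by $T_i^{-1/2}$ and time by $T_i^{-1}$, and divide the euclidean components of $h_i$ by $T_i^{(m-1)/2}$. By Lemma \ref{schauder} and \eqref{heq}, the resulting pairs converge locally uniformly on $\{x>0\}$ to a solution $u$ to the heat equation. It is defined on $[-1,\tau_\infty]\cap(-\infty,0)$ and satisfies $|u|\leq\rho^mx^{-1/2}$ and, by \eqref{init}, $u(-1)=v$. It is admissible, since $\Phi_i$ and $\ol\Phi_i$ are almost-K\"ahler. If $\tau_\infty<0$, then $\Pi_{\tau_\infty}u(\tau_\infty)=0$ by dominated convergence. Lemma \ref{flat}, (ii) gives $\Pi_{-1}v=0$, that is, $v=0$.

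The same argument applies to $\xi_i$ by Remark \ref{scalar}, because $f_i=o(\sigma^{m'-2})$ as $\sigma\to0$ by Lemma \ref{feedback}.

\smallskip
\noindent{\it Step 2: $\sup|h_i|/w\to0$.} Suppose that $|h_i|/w\geq c>0$ at points $o_i$. On any region where $\rho$ is bounded below, $h_i(-T_i)=0$ for large $i$ and $\partial_th_i$ is bounded, so $h_i=O(T_i)$. Hence $\rho_i:=\rho(o_i)\to0$.

Let $r_i:=r(o_i)$ and let $(y_i,t_i)$ be the coordinates of $o_i$. We rescale parabolically by $r_i^{-1}$, by using the dilations of $X$ and $\RR^d$, and consider $u_i:=h_i/w(o_i)$, extended by zero before the initial time. By Step 1, the initial values of $u_i$ tend to zero locally uniformly. In each of the cases below, the rescaled structures $\ol\Phi_i$ converge to a Ricci-flat K\"ahler structure. By Lemmas \ref{error} and \ref{schauder}, and since $w(o_i)\to0$, the pairs $u_i$ then converge locally uniformly to a continuous weak solution $u$ to \eqref{lin}. Thus $u$ is a smooth ancient solution, it satisfies \eqref{compat}, and it does not vanish at the limit of the points $o_i$.

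\begin{itemize}
\item[(a)] Assume that $r_i/\rho_i$ is bounded below. We center the rescaling at $(y,t)=(0,0)$. The limit space is $\{x>0\}\subset Y$, and $u$ is admissible with $|u|\leq C\rho^mx^{-1/2}$. It is defined up to the time $\tau_\infty:=\lim\tau_i/r_i^2$, and $\Pi_{\tau_\infty}u(\tau_\infty)=0$ if $\tau_\infty<0$. This contradicts Lemma \ref{flat}, (ii).
\end{itemize}

If $r_i/\rho_i\to0$, we center the rescaling at $(y_i,t_i)$ and only consider times $t\leq t_i$. On bounded rescaled regions, $\rho/\rho_i\to1$. On such regions, $\zeta/\zeta(y_i,t_i)\to1$ by \eqref{slow} if $r_i\leq\rho_i^4$, and $\zeta/r_i^2\to0$ otherwise. Two cases remain.

\begin{itemize}
\item[(b)] Assume that $\zeta(y_i,t_i)/r_i^2\to0$. The limit space is again $\{x>0\}\subset Y$, and $|u|\leq Cx^{-1/2}$. This contradicts Lemma \ref{flat}, (i).

\item[(c)] Assume that $\zeta(y_i,t_i)/r_i^2\to\zeta_\infty\ne0$, with convergent arguments. The limit space is $(X,\omega_X,g_{\zeta_\infty})\times\RR^d$, and $|u|\leq CH^{-1/2}$. The first integral condition in Lemma \ref{liouville} follows from \eqref{period}. By dominated convergence, the integrals in the second one are the limits of $b_a/(r_i^2w(o_i))$, which is $\prec\ep^{4.9}/\ep^{3.9}=\ep$ by Lemma \ref{feedback}. They therefore vanish, contradicting Lemma \ref{liouville}.
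\end{itemize}

\smallskip
\noindent{\it Step 3: $\sup\sigma^{-m'}|\xi_i|\to0$.} As above, $\xi_i=O(T_i)$ wherever $\sigma$ is bounded below. Suppose that $\sigma^{-m'}|\xi_i|\geq c$ at points where $\sigma=\sigma_i\to0$. We rescale by $\sigma_i^{-1}$ around $(0,0)$, divide by $\sigma_i^{m'}$ and extend by zero to the past. The sources and the initial values tend to zero locally uniformly. The limit is a nonzero ancient solution to the heat equation, bounded by $\sigma^{m'}$ and satisfying the terminal condition as in case (a). This contradicts Remark \ref{scalar}.

\smallskip
\noindent{\it Step 4: derivatives.} By interpolating between Step 2 and Lemma \ref{schauder}, we see that the last term of $\nca_i$ tends to zero. It remains to deal with the H\"older norms in \eqref{xi}. On cylinders of radius $\sigma/10$, Lemma \ref{feedback} and interpolation give
$$
\|f_i\|_\alpha\prec\ep^{2.75}, \qquad \|f_i\|_{1+\alpha}\prec\ep^{1.25}.
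$$
The function $\xi_i$ and the derivatives of order $\leq4$ of its initial value are $\prec\ep^{2.5}$. By the Schauder estimates,
$$
\|\ep^{-9/4}\xi_i\|_{2+\alpha}+\|\ep^{-1}\xi_i\|_{3+\alpha}\prec\ep^{1/4}
$$
on these cylinders. Such local norms are therefore uniformly small where $\sigma$ is small. Where $\sigma$ is bounded below, $\xi_i$ and $f_i$ vanish initially and are $O(T_i)$. Interpolation gives $\|f_i\|_{1+\alpha}\to0$ there, and hence $\|\xi_i\|_{3+\alpha}\to0$. Passing from local to global H\"older seminorms costs at most a factor $C\sigma^{-2}$, which does not affect these conclusions. Thus $\|\xi_i\|\to0$, and so $\nca_i\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix $T$ small. Let $\oca\subset\vca\times\vca'\times[-T,0)$ be the set of all $(v,v',\tau)$ for which the solution to \eqref{sys} exists on $[-T,\tau]$ and has $\nca<1$. (For $\tau=-T$, time derivatives are given by the equations.) By continuous dependence, $\oca$ is open and $\Psi$ is continuous on $\oca$.

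For any $\tau_1<0$, the zero set of $\Psi$ in $\oca\cap\{\tau\leq\tau_1\}$ is compact. Indeed, the corresponding solutions have $\nca\leq\unm$ by Proposition \ref{apriori}. They are therefore bounded with all their derivatives, and any limit of them is again a solution with $\nca\leq\unm$ and $\Psi=0$. Since $\dim(\vca\times\vca')=\dim(\pca\times\pca')$, the Brouwer degree at $0$ of $\Psi(\cdot,\cdot,\tau)$ on the slice of $\oca$ is well defined and independent of $\tau$.

We have that $(0,0,-T)\in\oca$. By \eqref{init}, up to a linear automorphism of $\pca\times\pca'$ given by rescaling,
$$
\Psi(v,v',-T)=\left(\Pi_{-1}v+O(T^{(m-1)/2}|v|^2),\;\Pi'_{-1}v'\right).
$$
For $T$ small, the origin is the only zero of this map with $|v|+|v'|\leq1$, and it is nondegenerate. The degree is thus $\pm1$, and so $\Psi(\cdot,\cdot,\tau)$ has a zero for every $\tau<0$. By letting $\tau\to0$ and passing to a subsequence, we obtain a smooth solution to \eqref{sys} on $[-T,0)$ such that $\nca\leq\unm$ on every $[-T,\tau]$. By Lemma \ref{gauge}, $\Phi(t)$ is a SCF-solution up to diffeomorphisms starting at the identity.

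It follows from Lemma \ref{error}, $\nca\leq\unm$ and \eqref{size} that
$$
|\Riem(g(t))|\leq Cr^{-2}\leq C|t|^{-q-1}.
$$
Let $o_t$ be a point of the sphere $S^2\times\{\sqrt{-t}\,y_*\}$, with $y_*$ as in Lemma \ref{zeta}, so that $r(o_t)^2$ is a constant multiple of $|t|^{q+1}$. Since $w\to0$ as $\rho\to0$, Lemma \ref{error} shows that $(M,r(o_t)^{-2}\Phi(t),o_t)$ converges in the pointed $C^2$ sense, as $t\to0$, to $(X,\omega_X,g_1)\times\RR^d$. The limit is not flat, so $\max|\Riem(g(t))|\geq C^{-1}|t|^{-q-1}$ for $t$ close to $0$. In particular, the solution does not extend to $t=0$. After translating time by $T$, this gives (i), (ii) and (iii).

It only remains to adjust the initial symplectic form. By construction, $\Phi(-T)=(\omega_*,g_*)$ outside a compact subset of $U$, and
$$
\omega(-T)=\omega_*+d(\eta\eta_1A)+d\beta_T,
$$
where $d\beta_T$ is the $2$-form part of $v_T$. The two primitives have disjoint compact supports in $U$, and each of the two exact forms is small with respect to an $\omega_*$-compatible metric. The segment from $\omega_*$ to $\omega(-T)$ therefore consists of symplectic forms. Moser's argument provides a diffeomorphism $\varphi$, supported in $U\subset B$, such that $\varphi^*\omega(-T)=\omega_*$. The metric $g:=\varphi^*g(-T)$ has all the required properties. \qed

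\begin{thebibliography}{MM}

\bibitem[A]{A} {\sc A. Appleton}, Eguchi-Hanson singularities in $U(2)$-invariant Ricci flow, {\it Peking Math. J.} {\bf 6} (2023), 1-141.

\bibitem[Ba]{Ba} {\sc G. Ball}, Static solutions to symplectic curvature flow in dimension four, arXiv:2310.00143.

\bibitem[Be]{Be} {\sc A. Besse}, Einstein manifolds, Springer-Verlag, 1987.

\bibitem[BK]{BK} {\sc S. Brendle, N. Kapouleas}, Gluing Eguchi-Hanson metrics and a question of Page, {\it Comm. Pure Appl. Math.} {\bf 70} (2017), 1366-1401.

\bibitem[DO]{DO} {\sc A. Deruelle, T. Ozuch}, Orbifold singularity formation along ancient and immortal Ricci flows, arXiv:2410.16075.

\bibitem[D]{D} {\sc S. Donaldson}, Adiabatic limits of co-associative Kovalev-Lefschetz fibrations, in: Algebra, geometry, and physics in the 21st century, {\it Progr. Math.} {\bf 324} (2017), 1-29.

\bibitem[EH]{EH} {\sc T. Eguchi, A. Hanson}, Self-dual solutions to Euclidean gravity, {\it Ann. Physics} {\bf 120} (1979), 82-106.

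\bibitem[F]{F} {\sc E. Fern\'andez-Culma}, Soliton almost K\"ahler structures on $6$-dimensional nilmanifolds for the symplectic curvature flow, arXiv:1303.5461.

\bibitem[K]{K} {\sc P. Kronheimer}, The construction of ALE spaces as hyper-K\"ahler quotients, {\it J. Diff. Geom.} {\bf 29} (1989), 665-683.

\bibitem[Kr]{Kr} {\sc N. Krylov}, Lectures on elliptic and parabolic equations in H\"older spaces, {\it Grad. Stud. Math.} {\bf 12}, Amer. Math. Soc., 1996.

\bibitem[L]{L} {\sc J. Lauret}, Curvature flows for almost-hermitian Lie groups, arXiv:1306.5931.

\bibitem[LW]{LW} {\sc J. Lauret, C. Will}, On the symplectic curvature flow for locally homogeneous manifolds, arXiv:1405.6065.

\bibitem[P]{P} {\sc J. Pook}, Homogeneous and locally homogeneous solutions to symplectic curvature flow, arXiv:1202.1427.

\bibitem[Sm]{Sm} {\sc D. J. Smith}, Stability of the almost hermitian curvature flow, preprint 2013 (arXiv).

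\bibitem[S]{S} {\sc M. Stolarski}, Curvature blow-up in doubly-warped product metrics evolving by Ricci flow, preprint 2019 (arXiv).

\bibitem[ST]{ST} {\sc J. Streets, G. Tian}, Symplectic curvature flow, {\it J. reine angew. Math.} {\bf 696} (2014), 143-185; arXiv:1012.2104.

\bibitem[TZ]{TZ} {\sc G. Tian, Z. Zhang}, On the K\"ahler-Ricci flow on projective manifolds of general type, {\it Chinese Ann. Math. Ser. B} {\bf 27} (2006), 179-192.

\bibitem[V]{V} {\sc J. J. L. Vel\'azquez}, Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow, {\it Ann. Scuola Norm. Sup. Pisa} {\bf 21} (1994), 595-628.

\end{thebibliography}

\end{document}
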